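# RESIDUAL INTERSECTIONS OF THE DIAGONAL AND THE DOLGACHEV–REIDER CONJECTURE

Claude

*Autonomous unpublished manuscript*

**Abstract** We prove the conjecture of Dolgachev and Reider that the universal bundles on the Grassmannian of lines in $\mathbf P^3$ are semistable on every smooth nondegenerate surface. It follows that the bidegree $(a,b)$ of a smooth congruence other than a plane satisfies the sharp inequalities $a\le 3b$ and $b\le 3a$. The proof rests on formulas for residual intersections of the diagonal.

## Introduction

Let $G\subset \mathbf P^5$ be the Grassmannian of lines in complex projective 3-space. A *congruence* is an irreducible surface $S\subset G$. Its *order* $a$ is the number of its lines through a general point, and its *class* $b$ is the number of its lines in a general plane. If $H$ denotes the hyperplane class, then $S$ has degree $d=H^2=a+b$.

A basic problem is to decide which bidegrees $(a,b)$ occur when $S$ is smooth. Dolgachev and Reider [6] approached it through the two universal bundles: the bundle $E$ whose fiber at a line $\ell$ is $H^0(\mathcal O_\ell(1))$, and the analogous bundle $Q$ for the dual projective space. On $S$ both have first Chern class $H$, while $c_2(E)=b$ and $c_2(Q)=a$. Such a bundle is *semistable* if every invertible subsheaf $A$ satisfies $AH\le d/2$, and *stable* if the inequality is always strict.

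**Conjecture** (Dolgachev–Reider). *If a smooth congruence lies in no hyperplane of $\mathbf P^5$, then the restrictions of $E$ and $Q$ to it are semistable.*

By Bogomolov's theorem [4], this would give $a\le 3b$ and $b\le 3a$. To our knowledge the best general estimate so far is the bound $a=O(b^{4/3})$ of Gross [8]. Arrondo and Cobo [1] verified the conjecture for $d\le 10$.

In this paper we prove the conjecture, under a weaker hypothesis and with a stronger conclusion. Suppose that $S$ is smooth and that no line of $\mathbf P^3$ meets all the lines of $S$. Then $E|_S$ and $Q|_S$ are semistable, and they are stable unless $S$ is a scroll with $a=b$ or a Veronese surface (Corollary 3.2). For every smooth congruence other than a plane we deduce (Corollary 3.3)
$$a\le 3b\qquad\hbox{and}\qquad b\le 3a .$$
The chords of a twisted cubic, with bidegree $(1,3)$, show that the constant cannot be lowered.

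The method is suggested by work of Chardin, Eisenbud and Ulrich [5]. They compute the numerical invariants of a residual intersection from the degrees of the equations and the conormal data of the scheme that is removed. When that scheme is the diagonal and the equations are linear, the nonnegativity of the residual degree becomes an inequality among Chern numbers [5, Section 3].

Here the equations come from a destabilizing subsheaf. Such a subsheaf of $E|_S$ marks a point $p(y)$ on the general line $y\in S$, and the resulting rational map $p:S\dashrightarrow\mathbf P^3$ has degree less than $d/2$ on a hyperplane section. After projecting to a plane, the equations $p(y_1)=p(y_2)$ define a residual intersection of the diagonal. Its positivity bounds the number
$$\nu=K_S^2-c_2(S)+4K_SH+6d$$
from above. But the self-intersection formula in $G$ says that $\nu=a^2+b^2-d$, and the two statements are incompatible. The main difficulty is that $p$ may have base points, contract curves, and fail to be birational, so that the residual scheme has components of several kinds.

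Section 1 contains the formulas we need. Since $S$ is smooth, we can compute on the blowup of the diagonal, as in the treatment of double points by Laksov [9] and Fulton [7, 9.3], using the secant bundles of Schwarzenberger [10]. In Section 2 we bound $\nu$ for any smooth projective surface that maps to a curve or to a surface in $\mathbf P^3$. Section 3 applies these bounds to congruences.

## 1. Formulas for residual intersections of the diagonal

We work over $\mathbf C$. In this section and the next, $S\subset\mathbf P^N$ is any smooth connected surface. We write $H$ for its hyperplane class, $K$ for its canonical class, $c_2=c_2(S)$, $d=H^2$, and $g$ for its sectional genus, so that $2g-2=d+KH$. We set
$$\nu=K^2-c_2+4KH+6d .$$
Classically $\nu$ counts the pinch points of a general projection to $\mathbf P^3$, but we use only the formula. Line bundles and divisor classes are denoted by the same letters.

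Let $W$ be the blowup of $S\times S$ along the diagonal, with exceptional divisor $\Delta$. The fiber of either projection $W\to S$ over a point $z$ is the blowup of $S$ at $z$, and $\Delta$ cuts out its exceptional curve. For a class $L$ on $S$, let $L_1,L_2$ be the two pullbacks to $W$. They agree on $\Delta$, and we write $L\Delta$ for $L_1\Delta=L_2\Delta$.

The conormal bundle of the diagonal is $\Omega_S$, so its Segre class is $1+K+(K^2-c_2)$. Let $\alpha_i$ be a class of codimension $i$ on $S\times S$, with restriction $\bar\alpha_i$ to the diagonal. By [7, 4.2.2] we have on $W$
$$\alpha_3\Delta=0,\qquad \alpha_2\Delta^2=-\bar\alpha_2,\qquad \alpha_1\Delta^3=K\bar\alpha_1,\qquad \Delta^4=c_2-K^2. \tag{1}$$

**Definition 1.1.** For a line bundle $L$ on $S$, let $L^{[2]}$ be the kernel of the difference map $L_1\oplus L_2\to L_1|_\Delta$. It is a bundle of rank 2, an extension of $L_1$ by $L_2-\Delta$. We set
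$$s_j(L)=\sum_{i=0}^j L_1^i\,(L_2-\Delta)^{j-i}.$$

Thus $s_j(L)$ is the pushforward of $c_1(\mathcal O(1))^{j+1}$ from the projective bundle of rank one quotients of $L^{[2]}$. Explicitly,
$$\begin{aligned}
s_1(L)&=L_1+L_2-\Delta,\\
s_2(L)&=L_1^2+L_1L_2+L_2^2-3L\Delta+\Delta^2,\\
s_3(L)&=L_1^2L_2+L_1L_2^2-6L^2\Delta+4L\Delta^2-\Delta^3 .
\end{aligned}$$
A point of $W$ determines a subscheme $\xi\subset S$ of length 2, and the fiber of $L^{[2]}$ there is $H^0(L|_\xi)$. A section $u$ of $L$ gives the section $(u(y_1),u(y_2))$ of $L^{[2]}$, whose value at this point is $u|_\xi$.

**Lemma 1.2.** *If $T\subset W$ is a subvariety of dimension $j$, then $s_j(H)\cdot T\ge0$. In particular $s_1(H)$ is nef.*

**Proof.** Since $H$ is very ample, $H^{[2]}$ is generated by global sections. Hence $\mathcal O(1)$ is nef on its projective bundle. $\square$

For $T=W$ the lemma says that $d^2\ge 10d+5KH+K^2-c_2$, which is the inequality of [5, Corollary 3.3].

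Now let $B$ be a line bundle on $S$, and let $u_1,u_2,u_3$ be sections of $B$ whose set $Z$ of common zeros is finite. Assume that $q=(u_1:u_2:u_3):S\dashrightarrow\mathbf P^2$ is dominant, of degree $e$. The equations
$$u_i(y_1)u_j(y_2)-u_j(y_1)u_i(y_2)=0$$
hold on the diagonal. Dividing them by the equation of $\Delta$, we obtain the *residual scheme* $R\subset W$. It is the scheme where the map $\mathcal O_W^3\to B^{[2]}$ given by the $u_i$ has rank at most 1.

Choose a dense open set $U_0\subset\mathbf P^2$ such that $U=q^{-1}(U_0)\subset S\setminus Z$ is finite and étale over $U_0$. Let $R_{\rm dom}$ be the closure in $W$ of the complement of the diagonal in $U\times_{U_0}U$. Each component $T$ of $R_{\rm dom}$ has the same degree $m_T$ over the two factors, namely its degree over $\mathbf P^2$ divided by $e$. We have $\sum m_T=e-1$.

**Theorem 1.3.** *Write $n=B^2$ and $t=BH$.*

(a) *The scheme $R$ is empty or of pure dimension 2, and its class is $s_2(B)$. One has*
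$$\begin{aligned}
R\cdot H_1B_2&=(n-1)t,\\
R\cdot s_2(H)&=t^2+2(n+1)d-9t+(2g-2)-3(B^2+KB)-\nu .
\end{aligned}$$

(b) *As cycles, $R=R_{\rm dom}+R_Z+R'$, where $R'$ is effective and $R_Z$ is a sum of $2(n-e)$ fibers of the two projections, counted with multiplicity.*

**Proof.** (a) A point $(y_1,y_2)\notin\Delta$ lies in $R$ exactly when $y_1\in Z$, or $y_2\in Z$, or $q(y_1)=q(y_2)$. The map $q$ is generically finite and contracts only finitely many curves, so these points form a set of dimension at most 2. A point of $\Delta$ over $S\setminus Z$ lies in $R$ exactly when the corresponding tangent direction is in the kernel of $dq$. Thus $R\cap\Delta$ has no point over $U$, and it too has dimension at most 2.

So $R$ has the expected codimension. By Porteous' formula [7, 14.4] its class is $c_1(B^{[2]})^2-c_2(B^{[2]})=s_2(B)$. For divisor classes $L,M$ on $S$, the formulas (1) give
$$\begin{aligned}
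R\cdot L_1M_1=R\cdot L_2M_2&=(n-1)\,LM, & R\cdot L_1M_2&=(BL)(BM)-LM,\\
R\cdot L\Delta&=(K+3B)L, & R\cdot\Delta^2&=-3(B^2+KB)-(K^2-c_2).
\end{aligned}$$
The first formula of (a) is a special case. Moreover
$$R\cdot s_2(H)=2(n-1)d+(t^2-d)-3(KH+3t)-3(B^2+KB)-(K^2-c_2).$$
Substituting $K^2-c_2=\nu-4KH-6d$ and $KH=2g-2-d$ gives the second.

(b) By the formula for $R\cdot L_1M_1$, the cycle $R$ has degree $n-1$ over the first factor. Over the open set $U$ of that factor, the support of $R$ is the disjoint union of $U\times Z$ and the complement of the diagonal in $U\times_{U_0}U$. Along the latter, $R$ coincides with the fiber product, so it is reduced and has degree $e-1$ over $U$. Hence the multiplicities in $R$ of the fibers $\{y_2=z\}$, for $z\in Z$, add up to $n-e$. The same holds for the fibers $\{y_1=z\}$. $\square$

## 2. Bounds for the number of pinch points

### 2.1 Maps to curves

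When $S$ maps to a curve, the residual scheme is a divisor and Lemma 1.2 applies directly.

**Proposition 2.1.** *Let $D$ be an effective divisor on $S\times S$ that contains the diagonal, and let $\bar D$ be the restriction of its class to the diagonal. Then*
$$\nu\le D\cdot(H_1^2H_2+H_1H_2^2)-\bar D\,(K+4H).$$

**Proof.** On $W$ the class $D-\Delta$ is effective, so $\Delta\cdot s_3(H)\le D\cdot s_3(H)$. By (1), the left side is $6d+4KH+K^2-c_2=\nu$, and the right side is the stated expression. $\square$

**Corollary 2.2.** (a) *If $S$ has a nonconstant rational function whose divisor of poles has degree $h<d$, then $\nu\le 2h(d-2)$.*

(b) *Let $\varphi:S\to\Gamma$ be a morphism onto a smooth curve of genus $g_\Gamma$. If the general fiber is a plane curve of degree $h$, then*
$$\nu\le 2hd+(2g_\Gamma-2)\,h(h+1).$$

**Proof.** (a) Let $F$ be the divisor of poles, and write the function as a quotient $v/v'$ of sections of $F$. Take for $D$ the divisor $v(y_1)v'(y_2)=v'(y_1)v(y_2)$, of class $F_1+F_2$. Proposition 2.1 gives
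$$\nu\le 2hd-2(K+4H)F .$$
It remains to see that $(K+2H)C\ge0$ for each irreducible component $C$ of $F$. Put $c=HC<d$. The Hodge index theorem gives $C^2\le c^2/d<c$. By adjunction, $KC\ge-2-C^2\ge-1-c$. Thus $(K+2H)C\ge c-1\ge0$.

(b) Take $D=S\times_\Gamma S$, and let $F$ be a general fiber. Then $D\cdot H_1^2H_2=D\cdot H_1H_2^2=hd$, and $\bar D$ is numerically equivalent to $(2-2g_\Gamma)F$. Since $F^2=0$, adjunction gives $KF=h(h-3)$. Hence $(K+4H)F=h(h+1)$. $\square$

### 2.2 Maps to surfaces in $\mathbf P^3$

Let $u_0,\dots,u_3$ be sections of a line bundle $B$ whose set $Z$ of common zeros is finite. Suppose that
$$p=(u_0:\dots:u_3):S\dashrightarrow\mathbf P^3$$
has degree $k$ onto a surface $\Sigma$ of degree $\sigma$. We put
$$e=k\sigma,\qquad n=B^2,\qquad t=BH .$$
The class $B$ is nef. By Bertini's theorem it contains an integral curve, so
$$B^2+KB\ge-2. \tag{2}$$

**Lemma 2.3.** *One has $2g-2\le t^2/\sigma+(\sigma-4)t$.*

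**Proof.** Let $\Sigma'$ be the minimal resolution of the normalization of $\Sigma$, and let $L$ be the pullback of the hyperplane class. The class $(\sigma-4)L-K_{\Sigma'}$ is represented by a divisor $N$ whose pushforward to the normalization is the conductor divisor, which is effective. By minimality, $N$ has nonpositive degree on every exceptional curve. Since the intersection form on these curves is negative definite, $N$ is effective.

Let $C$ be a general hyperplane section of $S$; it misses $Z$. Over a dense open subset of $\Sigma$, the pairs of distinct points with the same image form a family of dimension at most 2. Each pair imposes two conditions on hyperplanes, so $C$ contains only finitely many of them. Hence $C$ maps birationally onto a curve $C'\subset\Sigma'$. This curve has $LC'=t$, and it is not a component of $N$. Adjunction and the Hodge index theorem now give
$$2g-2\le C'^2+K_{\Sigma'}C'\le t^2/\sigma+(\sigma-4)t.\qquad\square$$

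**Theorem 2.4.** *With the notation above,*
$$\nu\le t^2+(2g-2)+(n-e)(t+2)+2(k+1)d+(e-k)(3t-d)-9t+6 .$$

**Proof.** Choose coordinates so that $(1:0:0:0)\notin\Sigma$. Resolve $p$ by a sequence of blowups $\tilde S\to S$ over $Z$. On $\tilde S$ we can write $u_i=fu_i'$, where $f$ is the equation of an effective exceptional divisor $F$, and the $u_i'$ are sections of $B'=B-F$ without common zeros.

By our choice of coordinates, $u_1',u_2',u_3'$ already have no common zero. Thus $q=(u_1:u_2:u_3)$ has base locus $Z$ and degree $e$, and Theorem 1.3 applies to it. We shall bound $R\cdot s_2(H)$ from below, one component at a time.

On a fiber of either projection, $s_2(H)$ has degree $d-1$. Therefore
$$R_Z\cdot s_2(H)=2(n-e)(d-1). \tag{3}$$

Next let $T$ be a component of $R_{\rm dom}$. We compute on a resolution $\tilde T$ of $T$ on which both projections lift to morphisms to $\tilde S$, and we use subscripts for the pullbacks of classes from $\tilde S$ as well. Since $q(y_1)=q(y_2)$ on $\tilde T$, there is an isomorphism $B_1'\cong B_2'$ taking $u_i'(y_1)$ to $u_i'(y_2)$ for $i=1,2,3$. On $\tilde T$ we have
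$$H_1^2=H_2^2=m_Td,\qquad H_1H_2\ge m_Td,\qquad H_2B_2=m_Tt, \tag{4}$$
where the inequality is the Hodge index theorem. Since $F_2$ is effective and $H_1$ is nef, we also have
$$H_1B_2\ge H_1B_2'=H_1B_1'=m_Tt. \tag{5}$$

Write $R_{\rm dom}=R_0+R_1$, where $R_0$ is the sum of the components on which $p(y_1)=p(y_2)$ identically. The degrees of $R_0$ and $R_1$ over $S$ are $k-1$ and $e-k$. The class $H_1B_2$ is a product of nef classes, so it is nonnegative on every component of $R$. Applying (5) to $R_0$ and using Theorem 1.3(a), we get
$$R_1\cdot H_1B_2\le (n-1)t-(k-1)t=(n-k)t. \tag{6}$$

Now suppose that $T$ is a component of $R_1$. As $T\not\subset\Delta$, the divisor $\Delta$ pulls back to an effective divisor on $\tilde T$. We claim that
$$B_2-\Delta\quad\hbox{is effective on }\tilde T. \tag{7}$$
Using the isomorphism $B_1'\cong B_2'$, form the section
$$w=f(y_2)\,\bigl(u_0'(y_1)-u_0'(y_2)\bigr)$$
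of $B_2$. It is nonzero, because $p(y_1)\ne p(y_2)$ at the general point of $T$. We must show that it is divisible by the equation of $\Delta$.

Consider a point of $\tilde T$ over a point $(y,y)$ of the diagonal, and let $\delta$ be a local equation of $\Delta$ there. Trivialize $B$ near $y$, so that the $u_i$ become functions. Then $\delta$ divides $u_i(y_1)-u_i(y_2)$ for every $i$. Choose $j\in\{1,2,3\}$ such that $u_j'(y_1)$, and hence $u_j'(y_2)$, does not vanish at our point. For $v=u_0/u_j=u_0'/u_j'$, both $v(y_1)$ and $v(y_2)$ are then regular. Up to a unit, $w$ equals
$$u_j(y_2)\bigl(v(y_1)-v(y_2)\bigr)=v(y_1)\bigl(u_j(y_2)-u_j(y_1)\bigr)+\bigl(u_0(y_1)-u_0(y_2)\bigr),$$
which is divisible by $\delta$. This proves (7).

The classes $s_1(H)$, $H_2$ and $B_2$ are nef. So on $\tilde T$ we have
$$(B_2-\Delta)\,s_1(H)\ge0,\qquad H\Delta\le H_2B_2=m_Tt,\qquad B\Delta\ge0 .$$
Insert these inequalities and (4) into the identity
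$$s_2(H)=(B_2-\Delta)\,s_1(H)+H_1^2+H_1H_2+H_2^2-H_1B_2-H_2B_2-H\Delta+B\Delta .$$
The result is $T\cdot s_2(H)\ge m_T(3d-2t)-T\cdot H_1B_2$. Summing over the components of $R_1$ and using (6), we obtain
$$R_1\cdot s_2(H)\ge(e-k)(3d-2t)-(n-k)t=3(e-k)(d-t)-(n-e)t. \tag{8}$$

On $R_0$ and $R'$ the class $s_2(H)$ is nonnegative by Lemma 1.2. Thus (2), (3), (8) and Theorem 1.3 give
$$t^2+2(n+1)d-9t+(2g-2)+6-\nu\ \ge\ 2(n-e)(d-1)+3(e-k)(d-t)-(n-e)t,$$
which rearranges to the assertion. $\square$

**Example 2.5.** Let $S$ be a smooth surface of degree $\sigma$ in $\mathbf P^3$, let $p$ be the inclusion, and take $H=jB$. The right side of Theorem 2.4 exceeds $\nu$ by $2(\sigma-1)(2\sigma-3)$, independently of $j$. In particular, equality holds for all the Veronese embeddings of the plane.

## 3. Applications to congruences of lines

Let $S\subset G$ be a smooth congruence of bidegree $(a,b)$. From now on $E$ and $Q$ denote the restricted bundles, and $\ell_y\subset\mathbf P^3$ is the line corresponding to $y\in S$. Recall that the lines through a point of $\mathbf P^3$ form a plane in $G$, as do the lines in a plane of $\mathbf P^3$.

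The self-intersection number of $S$ in $G$ is $a^2+b^2$, and it equals the second Chern class of the normal bundle. As $G$ is a quadric in $\mathbf P^5$, we have $c(T_G)=1+4H+7H^2+\cdots$. This gives the standard relation $a^2+b^2=7d+4KH+K^2-c_2$ (see [3]), that is,
$$\nu=a^2+b^2-d. \tag{9}$$

If $E$ is not stable, then saturating a subsheaf of degree at least $d/2$ gives an exact sequence
$$0\longrightarrow A\longrightarrow E\longrightarrow B\otimes\mathcal I_Z\longrightarrow0,\qquad t:=BH\le d/2, \tag{10}$$
where $A$ and $B$ are line bundles with $A+B=H$, and $Z$ is a finite scheme. The linear forms on $\mathbf P^3$ generate $E$, and hence they generate $B\otimes\mathcal I_Z$. They define a map $p:S\setminus Z\to\mathbf P^3$ with $p(y)\in\ell_y$. Let $\Sigma$ be the closure of its image.

**Theorem 3.1.** *Given a sequence* (10), *one of the following holds:*

(a) *$\Sigma$ is a point or a line, and $t=b$.*

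(b) *$S$ is a scroll over a curve, and $a=b=t$.*

(c) *$(S,H)\cong(\mathbf P^2,\mathcal O(2))$, $(a,b)=(3,1)$, and $t=2$.*

*In particular, if $t<d/2$ then* (a) *holds.*

**Proof.** Let $\tilde S\to S$ be a sequence of blowups over $Z$ on which $\mathcal I_Z$ generates an invertible ideal $\mathcal O(-F)$. Put
$$B'=B-F,\qquad e=B'^2,\qquad n=B^2 .$$
The map $p$ extends to a morphism on $\tilde S$, and the pullback of $E$ is an extension of $B'$ by $H-B'$. Hence $b=c_2(E)=(H-B')B'=t-e$. Using $F^2\le0$ and the Hodge index theorem, we get
$$b=t-e,\qquad a=d-t+e,\qquad 0\le e\le n\le t^2/d\le t/2. \tag{11}$$
If $\dim\Sigma\le1$, then $e=0$ and $t=b$. In particular (a) holds when $\Sigma$ is a point or a line. Four cases remain.

*Case 1: $\Sigma$ is a curve of degree $\gamma\ge2$.* Smooth congruences whose lines all meet a curve were classified by Arrondo and Gross [2], but we can argue directly.

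First, $Z$ is empty. Otherwise $B'F=-F^2>0$, so some exceptional curve over a point $z\in Z$ is not contracted by $p$. Its image lies in $\ell_z$ and in $\Sigma$, which would make $\Sigma$ a line.

Thus $p$ lifts to a morphism from $S$ to the normalization $\Gamma$ of $\Sigma$. A general fiber is smooth and consists of lines through one point, so it is a plane curve, say of degree $h$. Then $b=t=\gamma h$, and $a\ge b$ because $t\le d/2$. A general projection of $\Sigma$ to the plane shows that $2g_\Gamma-2\le\gamma(\gamma-3)$. By (9) and Corollary 2.2(b),
$$a^2+b^2-(2h+1)(a+b)\le\gamma(\gamma-3)h(h+1).$$
Since $b=\gamma h$, this can be rewritten as
$$(a-b)(a+b-2h-1)+b(\gamma-1)(h-1)\le0 .$$
Here $a+b\ge4h>2h+1$, so both terms are nonnegative. It follows that $a=b$ and $h=1$. All the fibers are then lines, and (b) holds.

In the other cases $\Sigma$ is a surface, and we use the notation of Subsection 2.2; the two definitions of $e$ agree. Since $e\ge1$, the relations (11) give $t\ge2$, $d\ge4$ and $a>b$.

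*Case 2: $\sigma=1$.* The equation of the plane $\Sigma$ is a section of $E$ whose zero scheme is $S\cap\Lambda$, where $\Lambda\subset G$ is the plane of lines contained in $\Sigma$. This section is nonzero, because $d>1$. It maps to zero in $B$, so it comes from a section of $A$. The divisor of the latter is a subscheme of $\Lambda$, and hence a plane curve of degree $r=d-t\ge t$. Therefore $A^2+KA=r(r-3)$.

By Lemma 2.3 and (2),
$$t(t-3)\ge2g-2=(A^2+KA)+(B^2+KB)+2AB\ge r(r-3)-2+2(t-n),$$
that is,
$$(r-t)(d-3)+2(t-n-1)\le0 .$$
As $t-n\ge t/2\ge1$, this forces $r=t=2$ and $n=e=1$. So $d=4$ and $(a,b)=(3,1)$. Since $F^2=e-n=0$, the scheme $Z$ is empty, and $p$ is a birational morphism onto the plane. Equality holds in the Hodge inequality $nd\le t^2$, so $H$ is numerically equivalent to $2B$. Thus $p$ is finite, and hence an isomorphism. This is (c).

*Case 3: $\sigma=2$.* The equation of $\Sigma$ can be written as $x_0x_3=x_1x_2$ with linear forms $x_i$, where $x_1=x_2$ if $\Sigma$ is a cone. Let $\varphi$ and $\psi$ be the pullbacks to $S$ of $x_1/x_0$ and $x_2/x_0$. Both are nonconstant.

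On a general hyperplane section $C$, the map $(1:\varphi:\psi:\varphi\psi)$ is given by sections of $B|_C$. Hence $\deg\varphi|_C+\deg\psi|_C\le t$, and one of the two functions has a divisor of poles of degree at most $t/2\le d/4$. By (9) and Corollary 2.2(a),
$$a^2+b^2\le d+\frac d2\,(d-2)=\frac{(a+b)^2}{2}.$$
This contradicts $a>b$.

*Case 4: $\sigma\ge3$.* Substitute (9) and (11) into Theorem 2.4. Bound $2g-2$ by Lemma 2.3, and $n$ by $t/2$. The result is $\Phi(d)\le0$, where
$$\begin{aligned}
\Phi(x)={}&(x-t+e)^2+(t-e)^2-(2k+3)x+(e-k)(x-3t)\\
&-t^2-\frac{t^2}{\sigma}-(\sigma-4)t-\Bigl(\frac t2-e\Bigr)(t+2)+9t-6 .
\end{aligned}$$
Since $e=k\sigma\ge3k$, the derivative $\Phi'(x)=2(x-t+e)+e-3k-3$ is positive for $x\ge2t$. Therefore
$$\Phi(d)\ge\Phi(2t)=\Bigl(\frac12-\frac1\sigma\Bigr)t^2-(\sigma+3k-6)\,t+2e^2+2e-6 .$$
From $(\sigma-3)(k-1)\ge0$ we get $\sigma+3k-6\le e$. As $\sigma\ge3$ and $e\ge3$, it follows that
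$$\Phi(d)\ge\frac{t^2}{6}-et+2e^2=\frac{(t-3e)^2}{6}+\frac{e^2}{2}>0,$$
a contradiction. $\square$

**Corollary 3.2.** *Let $S$ be a smooth congruence, and suppose that no line of $\mathbf P^3$ meets all the lines of $S$. Then $E$ and $Q$ are semistable. They are stable unless $S$ is a scroll with $a=b$ or $(S,H)\cong(\mathbf P^2,\mathcal O(2))$. In particular, the Dolgachev–Reider conjecture is true.*

**Proof.** Every line of $S$ meets $\Sigma$, so the hypothesis excludes case (a) of Theorem 3.1. This proves the assertions for $E$. Passing to the dual projective space interchanges $E$ with $Q$ and $a$ with $b$, and it preserves the incidence of lines. So the assertions hold for $Q$ too. Finally, the lines meeting a given line form a hyperplane section of $G$, so every nondegenerate congruence satisfies the hypothesis. $\square$

**Corollary 3.3.** *If $S$ is a smooth congruence other than a plane, then $a\le3b$ and $b\le3a$.*

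**Proof.** By duality it is enough to prove the first inequality. Bogomolov's theorem [4] states that a bundle of rank 2 on a smooth complex projective surface satisfies $c_1^2\le4c_2$ if it is semistable with respect to an ample class.

Suppose that $a>3b$. Then $c_1(E)^2-4c_2(E)=a-3b>0$, so there is a sequence (10) with $t<d/2$. By Theorem 3.1, $\Sigma$ is a point or a line. If it is a point, then $S$ is the plane of lines through it.

If $\Sigma$ is a line, then $p$ is a rational function whose divisor of poles has degree $t=b$, with $1\le b<d$. By (9) and Corollary 2.2(a) we have $a^2+b^2-d\le2b(d-2)$, or
$$a(a-2b-1)-b^2+3b\le0 .$$
But for $a\ge3b+1$ the left side is at least $2b^2+4b$, a contradiction. $\square$

**Remark 3.4.** Some hypothesis is needed in Corollary 3.2, since $E\cong\mathcal O\oplus\mathcal O(1)$ on the plane of lines through a point. Equality occurs in Corollary 3.3 for the chords of a twisted cubic and of an elliptic quartic, which form smooth congruences of bidegrees $(1,3)$ and $(2,6)$ (see [3]), and for their duals.
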